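# Mapping class groups are rigid under coarse embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a surface of complexity at least 2. We show that every coarse embedding of $\mathrm{Mod}(S)$ into itself, and every injective Lipschitz self-map, is uniformly close to a left multiplication, with the usual modification for the twice-punctured torus. It is enough that the map be Lipschitz with fibres of sublinear growth. Apart from the two hyperelliptic coincidences, there is no such map to the mapping class group of a different surface of equal or smaller complexity.

## 1. Introduction

Surfaces are connected, orientable, of finite type and of negative Euler characteristic. The surface $S_{g,n}$ has complexity $\xi=3g-3+n$, and we put $\rho=\lceil \xi/2\rceil$. We write $\mathrm{Mod}(S)$ for the extended mapping class group. Finitely generated groups carry left-invariant word metrics, and $B(r)$ is the ball of radius $r$ about the identity.

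### Previous results

Behrstock, Kleiner, Minsky and Mosher [BKMM] proved that if $\xi(S)\ge2$ and $S\ne S_{1,2}$, then every quasi-isometry of $\mathrm{Mod}(S)$ is uniformly close to a left multiplication. Quasi-isometric rigidity was also proved by Hamenstädt [Ham]. Bowditch [Bo2] removed coarse surjectivity: if $\xi(S)=\xi(S')\ge4$, a quasi-isometric embedding $\mathrm{Mod}(S)\to\mathrm{Mod}(S')$ forces $S\cong S'$ and is close to a left multiplication. These theorems assume a linear lower bound on distances.

For coarse embeddings, Hagen and Sisto [HS] showed that a product of $k$ nonabelian free groups can coarsely embed in $\mathrm{Mod}(S')$ only if $k\le\rho(S')$. So a coarse embedding $\mathrm{Mod}(S)\to\mathrm{Mod}(S')$ forces $\rho(S)\le\rho(S')$. They note that $\mathrm{Mod}(S_{g-1,2})$ coarsely embeds in $\mathrm{Mod}(S_{g,0})$ while $\mathrm{Mod}(S_{g-1,4})$ does not, and they leave open the case of three punctures.

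Gurieva [Gu], building on Kida [Ki], proved rigidity for measurable self-embeddings. This does not cover coarse embeddings, which need not provide an invariant measure.

### New results

Let $\kappa$ be a nondecreasing function with $\kappa(r)/r\to0$. Call a map between finitely generated groups *$(L,\kappa)$-admissible* if it is $L$-Lipschitz and each fibre has at most $\kappa(r)$ points in any ball of radius $r$. Call it *$L$-regular* if it is $L$-Lipschitz and at most $L$-to-one. Then

$$\text{quasi-isometric embedding}\Rightarrow\text{coarse embedding}\Rightarrow\text{regular}\Rightarrow\text{admissible}.$$

**Theorem A.** *Suppose $\xi(S)\ge2$ and $\xi(S')\le\xi(S)$. Let $f:\mathrm{Mod}(S)\to\mathrm{Mod}(S')$ be $(L,\kappa)$-admissible.*

1. *Either $S'\cong S$, or $\{S,S'\}$ is $\{S_{1,2},S_{0,5}\}$ or $\{S_{2,0},S_{0,6}\}$.*
2. *If $S'=S\ne S_{1,2}$, there is $g\in\mathrm{Mod}(S)$ with $d(f(x),gx)\le M$ for all $x$. The constant $M$ depends only on $S$, the word metric, $L$ and $\kappa$.*

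The hyperelliptic quotients $\mathrm{Mod}(S_{1,2})\to\mathrm{Mod}(S_{0,5})$ and $\mathrm{Mod}(S_{2,0})\to\mathrm{Mod}(S_{0,6})$ are quasi-isometries, and composition with quasi-isometries preserves admissibility. So part 2, applied to the spheres, classifies $f$ in the remaining cases too. In every case $f$ is a quasi-isometry.

In particular:

- $\mathrm{Mod}(S)$ is coarsely co-Hopfian, in the sense of [KaL], whenever $\xi(S)\ge2$.
- The complexity $\xi$ itself is monotone under coarse embeddings.
- For $g\ge2$, $\mathrm{Mod}(S_{g-1,3})$ does not coarsely embed in $\mathrm{Mod}(S_{g,0})$. This settles the case left open in [HS].

We also strengthen the group-theoretic rigidity theorem of [BKMM, Ham].

**Theorem B.** *Let $\xi(S)\ge2$, and let $\Gamma$ be a finitely generated group with regular maps $\mathrm{Mod}(S)\to\Gamma$ and $\Gamma\to\mathrm{Mod}(S)$. Then both maps are quasi-isometries. Hence a finite-index subgroup of $\Gamma$ maps to $\mathrm{Mod}(S)/\mathrm{centre}$ with finite kernel and finite-index image.*

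Both complexity hypotheses in Theorem A are sharp. In complexity 1 the groups are virtually free. Mosher's sections of the Birman sequence [Mo] give quasi-isometric embeddings $\mathrm{Mod}(S_{g,n})\to\mathrm{Mod}(S_{g,n+1})$.

### Method

An admissible map might collapse twist flats in the asymptotic cone, so the arguments of [BKMM, Bo2] do not apply directly. Instead we restrict it to a product of $\rho(S)$ free groups and project to the pants graph. Random flats in this product are almost undistorted, and this implies that two such restrictions at finite distance are at *uniformly* bounded distance (§3). Acylindricity then controls the twists commuting with the product (§5). Growth arguments show that every twist line maps near a twist line (§4, §6), which gives a map of curve graphs (§7).

The projection to the pants graph and a count like Lemma 3.1 appear in [HS]. Lemma 3.3 is a version of an argument of Kleiner and Leeb [KL]. Maximal products of free groups are used to recognise twists, in the measurable setting, in [Ki, Gu]. The proof of Theorem A does not use quasi-isometric rigidity.

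## 2. Background

Put $G=\mathrm{Mod}(S)$, $G'=\mathrm{Mod}(S')$, $\xi=\xi(S)$, $\xi'=\xi(S')$ and $k=\rho(S)$, so that $\rho(S')\le k$. An infinite group has no admissible map to a finite one, so we assume $\xi'\ge1$.

Fix $L$ and $\kappa$. A constant is *uniform* if it depends only on these data, the word metrics, and finitely many curves chosen in advance. It never depends on the map $f$ or on a point of $G$.

Curves are essential simple closed curves up to isotopy. Two curves *cross* if their intersection number is positive. Multicurves may be empty. A *domain* is a component of positive complexity of the complement of a multicurve. We use the following known facts.

**(F1) Twists** [FM, FLM]. For a multicurve $\sigma$, the group $T_\sigma$ generated by the Dehn twists $t_a$, $a\in\sigma$, is free abelian of rank $|\sigma|$ and undistorted. We have $T_\sigma\cap T_{\sigma'}=T_{\sigma\cap\sigma'}$. An element of $T_\sigma$ that fixes a curve $b$ involves no twist about a curve crossing $b$. If $a$ crosses $b$, then $t_a^2,t_b^2$ freely generate a free group.

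**(F2) Disjoint domains** [BF]. A surface $Y$ contains $\rho(Y)$ disjoint domains of complexity one. Any disjoint domains $V_i\subset Y$ satisfy $\sum(\xi(V_i)+1)\le\xi(Y)+1$, and hence $\sum\rho(V_i)\le\rho(Y)$.

**(F3) Dimension.** The pants graph $\mathcal P(Y)$ is quasi-isometric to the Weil–Petersson completion of Teichmüller space [Br], which is CAT(0) [Wo]. Compact subsets of its asymptotic cones have topological dimension at most $\rho(Y)$ [BM].

Fix a pants decomposition $P_0$ of $S'$ and put $\hat d(y,z)=d_{\mathcal P(S')}(yP_0,zP_0)$. This is a left-invariant pseudometric on $G'$, bounded by a multiple of $d$.

For a domain $W\subseteq S'$, let $\pi_W$ be subsurface projection to the curve graph $\mathcal C(W)$, which means the Farey graph when $\xi(W)=1$. Put $d_W(y,z)=\operatorname{diam}(\pi_W(yP_0)\cup\pi_W(zP_0))$.

**(F4) Distance formula** [MM, §8; Br; BM]. There is $c_0$ with $d_W\le c_0\hat d+c_0$ for all domains $W$. There is $\theta_0$ such that, for each $\theta\ge\theta_0$, the quantities
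$$\hat d(y,z)\qquad\text{and}\qquad\sum_{W:\ d_W(y,z)\ge\theta}d_W(y,z)$$
agree up to multiplicative and additive constants depending on $\theta$. The same formula holds in the pants graph of each domain $V$. There is a uniformly coarsely Lipschitz map $\mathcal P(S')\to\mathcal P(V)$ that changes $\pi_W$ by a uniformly bounded amount for all $W\subseteq V$.

**(F5) Hierarchy paths** [MM, §5, Theorem 6.10, §8]. Fix a complete clean marking $\mu_0$ with base $P_0$. There is an integer $K$ such that, for each $g\in G'$, some sequence of complete clean markings from $\mu_0$ to $g\mu_0$ has the following properties. It has at most $K(|g|+1)$ steps, each of length at most $K$ in the marking graph, and the base changes at most $K(\hat d(1,g)+1)$ times.

Such a sequence comes from resolving a hierarchy. The base changes only along non-annular geodesics, whose total length is comparable to the pants distance.

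**(F6) Acylindricity** ([Bo1]; for the Farey graph, see [Os, Proposition 5.2]). For each $r$ there are $R,N$ such that, for any domain $W$ and any two vertices of $\mathcal C(W)$ at distance at least $R$, at most $N$ elements of $\mathrm{Mod}(W)$ move both by at most $r$.

**(F7) Curve complexes.** In complexity at least 2, the only distinct surfaces with isomorphic curve complexes are the two pairs in Theorem A(1). Except on $S_{1,2}$, every automorphism is induced by a mapping class [Iv, Ko, Lu]. In complexity at least 3 the curve complex is simply connected [Har]. Every edge-preserving self-map of $\mathcal C(S_{0,5})$ is an automorphism ([Ir]; see also [He]).

## 3. Products of free groups

**Lemma 3.1.** *For each $\lambda>0$ there is $C_\lambda$ such that, for all $m,n\ge0$,*
$$\#\{g\in G':|g|\le n,\ \hat d(1,g)\le m\}\le C_\lambda^{m+1}e^{\lambda n}.$$

*Proof.* Divide the sequence in (F5) into at most $J=K(m+1)+1$ runs, on each of which the base is constant.

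The clean markings with a given base form finitely many orbits of the twist group of that base, and twist groups are undistorted. So, given the first marking of a run with $r$ steps, there are at most $c(r+1)^{\xi'}$ possibilities for its last marking together with the first marking of the next run. Here $c\ge1$ is uniform.

The run lengths sum to at most $K(n+1)$. The number of possibilities for $g\mu_0$ is therefore at most
$$\sum_{j\le J}\ \sum_{r_1+\dots+r_j\le K(n+1)}\ \prod_{i=1}^j c(r_i+1)^{\xi'}\ \le\ Je^{\lambda(n+1)}\Big(\sum_{r\ge0}c(r+1)^{\xi'}e^{-\lambda r/K}\Big)^J.$$
The series converges, and $\mu_0$ has finite stabiliser. ∎

Let $F=\prod_{j=1}^k\langle a_j,b_j\rangle$ be a product of $k$ free groups of rank two, with its standard word metric. In the rest of this section, admissible maps $F\to G'$ have fixed parameters $(L_1,\kappa_1)$, on which constants may depend. Give $\mathbb Z^k$ and $\mathbb R^k$ the $\ell^1$ norm.

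**Lemma 3.2 (random flats).** *There is $\varepsilon>0$ such that the following holds for all sufficiently large $D$. Given admissible maps $\Phi_0,\Phi_1:F\to G'$, there are isometric embeddings $\iota,\iota':\mathbb Z^k\to F$ sending $0$ to $1$ such that, for $i=0,1$ and $|v|,|w|\le D^2$,*
$$\hat d(\Phi_i\iota(v),\Phi_i\iota(w))\ge\varepsilon|v-w|-\sqrt D,\quad\text{and likewise for }\iota',\tag{1}$$
$$\hat d(\Phi_i\iota(v),\Phi_i\iota'(w))\ge\varepsilon(|v|+|w|)-\sqrt D.\tag{2}$$

*Proof.* For each $j$ choose an infinite sequence of letters from $\{a_j,b_j\}$ and another from $\{a_j^{-1},b_j^{-1}\}$, all independently and uniformly. For $s\ge0$, let $\iota_j(s)$ and $\iota_j(-s)$ be the products of the first $s$ letters of the respective sequences. Then $\iota=(\iota_1,\dots,\iota_k)$ is an isometric embedding. Let $\iota'$ be an independent copy.

Consider either of the triples
$$(p,q,r)=(\iota(v),\iota(w),|v-w|),\qquad (p,q,r)=(\iota(v),\iota'(w),|v|+|w|).$$
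In both cases $d(p,q)\le r$. After possibly exchanging $p$ and $q$, at least $r/(2k)$ of the random letters are used in $q$ but not in $p$. To see this, take the largest coordinate of $v-w$ in the first case, and the largest coordinate of $v$ or $w$ in the second.

Condition on all the other letters. Then $p$ is fixed, and $q$ is uniformly distributed on at least $2^{r/(2k)}$ points within distance $r$ of $p$. By Lemma 3.1,
$$\Pr\big[\hat d(\Phi_i(p),\Phi_i(q))\le\varepsilon r\big]\le 2^{-r/(2k)}\,\kappa_1(r)\,C_\lambda^{\varepsilon r+1}e^{\lambda L_1r}.$$
Choose $\lambda$ small, and then $\varepsilon\le1$ small. The right side is then at most $Ce^{-cr}$, with $C,c>0$ independent of $\Phi_i$.

The required inequalities are trivial when $r\le\sqrt D$. The number of remaining inequalities is polynomial in $D$, and each fails with probability at most $Ce^{-c\sqrt D}$. For large $D$ they hold simultaneously with positive probability. ∎

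**Lemma 3.3.** *Let $Z$ be a CAT(0) space whose compact subsets have dimension at most $k$. If $e_0,e_1:\mathbb R^k\to Z$ are bilipschitz embeddings with $\sup_v d(e_0(v),e_1(v))<\infty$, then $e_1(0)\in e_0(\mathbb R^k)$.*

*Proof.* Suppose not. Let $h:\mathbb R^k\times[0,1]\to Z$ be the geodesic homotopy from $e_0$ to $e_1$. Its tracks have bounded length. So, for a large closed ball $Q$ about $0$, the compact set $A=e_0(Q)\cup h(\partial Q\times[0,1])$ misses $e_1(0)$. Choose a smaller closed ball $Q'$ about $0$ with $e_1(Q')\cap A=\emptyset$.

Define a continuous map
$$q:A\cup e_1(Q)\to Q'/\partial Q'\cong\mathbb S^k$$
to be $e_1^{-1}$ on $e_1(Q')$ and the base point elsewhere. The compact set $h(Q\times[0,1])$ has dimension at most $k$, so $q$ extends over it [HW, Theorem VI.4].

On the sphere $\partial(Q\times[0,1])$, the map $q\circ h$ collapses the complement of the disc $Q'\times\{1\}$, so it has degree $\pm1$. But it extends over the ball $Q\times[0,1]$, a contradiction. ∎

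**Proposition 3.4.** *There is $M_0$ such that any admissible maps $\Phi_0,\Phi_1:F\to G'$ with $D:=\sup_u\hat d(\Phi_0(u),\Phi_1(u))<\infty$ satisfy $D\le M_0$.*

*Proof.* Otherwise take pairs $\Phi_0^n,\Phi_1^n$ with finite $D_n\to\infty$. Since $\hat d$ is integer-valued, the supremum is attained. After translating in $F$, it is attained at $u=1$.

Take $\iota_n,\iota_n'$ from Lemma 3.2 with $D=D_n$. Let $Z$ be the asymptotic cone of $\mathcal P(S')$ with scales $D_n$ and base points $\Phi_0^n(1)P_0$. By (1), the maps $v\mapsto\Phi_i^n\iota_n(\lfloor D_nv\rfloor)P_0$ have as ultralimit a bilipschitz embedding $e_i:\mathbb R^k\to Z$. Define $e_i'$ in the same way using $\iota_n'$. Then
$$d(e_0(v),e_1(v))\le1,\quad d(e_0'(v),e_1'(v))\le1,\quad e_i(0)=e_i'(0),\quad d(e_0(0),e_1(0))=1.$$

By (F3), $Z$ is bilipschitz homeomorphic to a space as in Lemma 3.3. Hence $e_1(0)\in e_0(\mathbb R^k)\cap e_0'(\mathbb R^k)$. By (2), this intersection is $\{e_0(0)\}$, a contradiction. ∎

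For $\Phi:F\to G'$, let $\mathcal W(\Phi,\theta,R)$ be the set of domains $W$ such that $d_W(\Phi(u),\Phi(u'))\ge\theta$ for some $u,u'\in B(R)$. It is finite when $\theta\ge\theta_0$.

**Lemma 3.5.** *For every sufficiently large $\theta$ there is $R$ with the following property. For each admissible $\Phi$, the components $V_i$ of the subsurface filled by $\mathcal W(\Phi,\theta,R)$ satisfy $\sum\rho(V_i)\ge k$.*

*Proof.* Otherwise take counterexamples $\Phi_n$ for $R=n^2$. Pass to a subsequence on which the number and topological types of the $V_i$ are constant.

For two points of $\Phi_n(B(n^2))$, every term in the distance formula with threshold $\theta$ comes from a domain inside some $V_i$. Since $\theta$ is large, (F4) shows that projection to $\prod_i\mathcal P(V_i)$ is a quasi-isometric embedding on $(\Phi_n(B(n^2)),\hat d)$, with constants independent of $n$.

Apply Lemma 3.2 with $D=n$ and $\Phi_0=\Phi_1=\Phi_n$, and rescale by $n$. This gives a bilipschitz embedding of $\mathbb R^k$ in a product of asymptotic cones of the $\mathcal P(V_i)$. By (F3), compact subsets of that product have dimension at most $\sum\rho(V_i)<k$, a contradiction. ∎

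## 4. Tame multicurves

Fix a finite set $\mathcal A$ of representatives for the $G'$-orbits of curves on $S'$. A curve is *$M$-short at $y\in G'$* if it lies in $yB(M)\mathcal A$. Only finitely many curves are $M$-short at $y$, and they are $(M+d(y,z))$-short at $z$. A set of curves is *$M$-short along* $\Lambda\subset G'$ if each member is $M$-short at each point of $\Lambda$.

We say that $\Lambda$ *$M$-follows* a multicurve $\sigma$ if $\sigma$ is $M$-short along $\Lambda$ and
$$\Lambda\subset T_\sigma\,y\,B(M)\quad\text{for every }y\in\Lambda.$$
In that case any subset of the $r$-neighbourhood of $\Lambda$ $(M+2r)$-follows $\sigma$. We say that $\Lambda$ *follows* $\sigma$ if it $M$-follows $\sigma$ for some $M$.

**Lemma 4.1.** *For each $M$ there is $M'$ such that the following hold.*

(a) *If a set of curves $\Delta$ is $M$-short at $y$ and at $z$, then $z\in\mathrm{Fix}(\Delta)\,yB(M')$, where $\mathrm{Fix}$ is the pointwise stabiliser.*

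(b) *If a multicurve $\sigma$ is $M$-short at $y$, then $T_\sigma yB(M)$ has at most $M'(r+1)^{|\sigma|}$ points within distance $r$ of $y$.*

(c) *If $\Lambda$ $M$-follows $\sigma_1$ and $\sigma_2$, then it $M'$-follows $\sigma_1\cap\sigma_2$.*

(d) *If $\Lambda$ $M$-follows $\sigma$ and the curve $b$ is $M$-short along $\Lambda$, then $\Lambda$ $M'$-follows the set of curves of $\sigma$ that do not cross $b$.*

(e) *If a pants decomposition $P$ is $M$-short along $\Lambda$, then $\Lambda$ $M'$-follows $P$.*

*Proof.* Translate the point $y$ to $1$. There are then finitely many possibilities for the curves involved, so it suffices to treat each one separately.

For (a), the coset $\mathrm{Fix}(\Delta)z$ is determined by the tuple $(z^{-1}a)_{a\in\Delta}$, which lies in a finite set. Part (b) holds because $T_\sigma$ is undistorted.

For any subgroups $H_1,H_2$ and finite set $B$, the set $H_1B\cap H_2B$ is a finite union of right cosets of $H_1\cap H_2$. With (F1) this gives (c), and with (F1) and (a) it gives (d). Part (e) follows from (a), since $T_P$ has finite index in $\mathrm{Fix}(P)$. ∎

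From now on $f:G\to G'$ denotes an arbitrary $(L,\kappa)$-admissible map. For a multicurve $\sigma$ on $S$ and $x\in G$,
$$f(xT_\sigma)\text{ follows }\sigma'\quad\Longrightarrow\quad|\sigma'|\ge|\sigma|.\tag{3}$$
Indeed, $xT_\sigma$ has at least $r^{|\sigma|}$ points within distance $O(r)$ of $x$. By (b) they have $O(r^{|\sigma'|})$ images, and each image has $o(r)$ preimages among them.

**Definition.** A multicurve $\sigma$ on $S$ is *tame* if there is $M$ such that, for all $f$ and all $x\in G$, the set $f(xT_\sigma)$ $M$-follows some multicurve with at most $|\sigma|$ components.

By (3), that multicurve has exactly $|\sigma|$ components. By (3) and (c), it is contained in every multicurve that $f(xT_\sigma)$ follows, so it is unique. The coset $xT_\sigma=T_{x\sigma}x$ is at finite Hausdorff distance from $T_{x\sigma}$. Thus the multicurve depends only on $f$ and $x\sigma$, and we denote it by $\varphi(x\sigma)$.

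Translates of tame multicurves are tame, because $xT_{g\sigma}$ is within Hausdorff distance $|g|$ of $xgT_\sigma$. If $\sigma_1\subset\sigma_2$ are both tame, then $\varphi(\sigma_1)\subset\varphi(\sigma_2)$.

**Lemma 4.2.** *Let $\sigma$ be tame, let $\beta\in\sigma$, and let $\beta'$ cross $\beta$. There is a finite set $E\subset\langle t_\beta,t_{\beta'}\rangle$ such that, for every $f$ and $x$, some $h\in E$ satisfies $\varphi(xh\sigma)\ne\varphi(x\sigma)$.*

*Proof.* Put $t=t_\beta^2$, $u=t_{\beta'}^2$ and $m=|\sigma|+1$. Let $E$ consist of the words
$$t^{n_1}u\cdots t^{n_j}u,\qquad 0\le j\le m,\quad 1\le n_i\le N,$$
where $N$ is chosen below. Suppose that $\varphi(xh\sigma)=\sigma'$ for all $h\in E$.

Let $M$ be the tameness constant of $\sigma$. For $h\in E$ and any $n$,
$$f(xht^nu)\in T_{\sigma'}f(xh)B(M+L|u|).$$
By induction, $f(xE)\subset T_{\sigma'}f(x)B(m(M+L|u|))$.

By (F1), $E$ has at least $N^m$ elements. They have length at most $cN$, with $c$ uniform. Lemma 4.1(b) gives $N^m\le C\kappa(cN)N^{m-1}$, with $C$ uniform and independent of $N$. This fails for a sufficiently large uniform $N$. ∎

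**Lemma 4.3.** *Every subset of a tame multicurve is tame.*

*Proof.* It suffices to treat $\sigma_0=\sigma\setminus\{\beta\}$ with $\sigma$ tame. Choose $\beta'$ crossing $\beta$ and disjoint from $\sigma_0$. Given $f$ and $x$, take $h\in E$ from Lemma 4.2.

Since $h$ commutes with $T_{\sigma_0}$, the set $xT_{\sigma_0}$ lies both in $xT_\sigma$ and in the $|h|$-neighbourhood of $xhT_\sigma$. So $f(xT_{\sigma_0})$ uniformly follows both $\varphi(x\sigma)$ and $\varphi(xh\sigma)$. By Lemma 4.1(c) it uniformly follows their intersection, which has at most $|\sigma|-1$ components. ∎

**Lemma 4.4.** *If $\alpha,\beta$ are distinct disjoint tame curves, then $\varphi(\alpha),\varphi(\beta)$ are distinct and disjoint.*

*Proof.* Let $M$ be a tameness constant for both curves. Each $t\in T_\alpha$ fixes $\beta$, so $f(tT_\beta)$ $M$-follows $\varphi(\beta)$. In particular $\varphi(\beta)$ is $M$-short along $f(T_\alpha)$.

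If $\varphi(\beta)$ crossed $\varphi(\alpha)$, then $f(T_\alpha)$ would follow the empty multicurve by Lemma 4.1(d), contrary to (3).

If $\varphi(\alpha)=\varphi(\beta)=a$, then $a$ is $M$-short along $f(T_\alpha T_\beta)$, and $f(T_\alpha T_\beta)\subset T_af(1)B(2M)$. So $f(T_{\{\alpha,\beta\}})$ follows a single curve, again contrary to (3). ∎

Consequently $\varphi(\sigma)=\{\varphi(\beta):\beta\in\sigma\}$ for every tame $\sigma$.

## 5. Splittings are tame

On a surface of complexity $\xi$, call a multicurve a *splitting* if its complement consists of $k$ domains of complexity one, its *pieces*, and possibly some pairs of pants. A splitting has $\xi-k$ curves.

**Proposition 5.1.** *Suppose an admissible map $G\to G'$ exists. Then $\xi'=\xi$, every splitting $\tau$ of $S$ is tame, and $\varphi(\tau)$ is a splitting of $S'$.*

*Proof.* In each piece of $\tau$, take the squared twists about two crossing curves. They generate $k$ commuting free groups with trivial centre. So together they generate a copy of $F$ in $G$, and this copy commutes with $T_\tau$.

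Fix $f$ and $x$. For $t\in T_\tau$ and $u\in F$, put
$$\Phi_t(u)=f(xtu),\qquad y_t=\Phi_t(1)=f(xt).$$
The maps $\Phi_t$ are admissible with uniform parameters $(L_1,\kappa_1)$.

*Step 1: the maps $\Phi_t$ have almost the same projections.* Since $F$ commutes with $T_\tau$, we have $d(\Phi_s(u),\Phi_t(u))\le L\,d(s,t)$ for all $u$. Proposition 3.4 and (F4) give a uniform $r_0$ such that
$$d_W(\Phi_s(u),\Phi_t(u))\le r_0\tag{4}$$
for all $s,t\in T_\tau$, all $u\in F$ and all domains $W$.

Let $R_0,N_0$ be the constants of (F6) for $r_0$. Choose $\theta$ large enough for Lemma 3.5 and so that $\theta-2r_0\ge\max(\theta_0,R_0+2c_0)$. Take $R$ from that lemma. Put $\mathcal W=\mathcal W(\Phi_1,\theta,R)$, and let $V=V_1\sqcup\dots\sqcup V_m$ be the subsurface it fills.

We have $\sum\rho(V_i)\ge k\ge\rho(S')$. By (F2), all other components of $S'\setminus\partial V$ are pairs of pants.

*Step 2: $\partial V$ is uniformly short.* For $W\in\mathcal W$ choose $u_W,u_W'\in B(R)$ with $d_W(\Phi_1(u_W),\Phi_1(u_W'))\ge\theta$. By (4),
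$$d_W(\Phi_t(u_W),\Phi_t(u_W'))\ge\theta-2r_0\quad\text{for all }t\in T_\tau.\tag{5}$$
Thus two points of $B(L_1R)$ have projection distance at least $\theta_0$ in $y_t^{-1}W$. By (F4), $y_t^{-1}W$ belongs to a finite set of domains independent of $f,x,t$.

Hence $|\mathcal W|$ is uniformly bounded, and $y_t^{-1}\mathcal W$ ranges over a fixed finite collection. In particular $\partial V$ is uniformly short along $f(xT_\tau)$.

*Step 3: $f(xT_\tau)$ meets boundedly many cosets of $T_{\partial V}$.* Let $H\le G'$ be the group fixing every curve in every $W\in\mathcal W$. These curves fill each $V_i$, and the remaining components of $S'\setminus\partial V$ are pants. So a finite-index subgroup of $H$ restricts trivially to every component of $S'\setminus\partial V$. It follows that $T_{\partial V}$ has finite index in $H$. The index is uniformly bounded, since $y_1^{-1}\mathcal W$ lies in a fixed finite collection.

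Define the *type* of $t\in T_\tau$ to be the pair of tuples
$$\big(y_t^{-1}\Phi_t(u)\big)_{u\in B(R)},\qquad\big(y_t^{-1}W\big)_{W\in\mathcal W}.$$
The number of types is uniformly bounded.

Fix $t$, and let $s$ have the same type. Then $g=y_sy_t^{-1}$ preserves every $W\in\mathcal W$, and $g\Phi_t(u)=\Phi_s(u)$ for $u\in B(R)$. In $\mathcal C(W)$ choose one vertex from the projection of $\Phi_t(u_W)P_0$ and one from that of $\Phi_t(u_W')P_0$. By (5) they are at least $R_0$ apart, and by (4) the element $g$ moves each by at most $r_0$.

By (F6), as $s$ varies there are at most $N_0^{|\mathcal W|}$ possibilities for the action of $g$ on $\bigsqcup_{W\in\mathcal W}\mathcal C(W)$, and hence for the coset $Hy_s$. Therefore $f(xT_\tau)$ meets a uniformly bounded number of right cosets of $H$, and so of $T_{\partial V}$.

*Step 4: conclusion.* Give $T_{\partial V}\backslash G'$ the quotient metric. The Cayley graph of $T_\tau$ is connected and $f$ is Lipschitz. So any two points in the image of $f(xT_\tau)$ are joined, within that image, by a chain with uniformly bounded steps. The image has uniformly bounded cardinality, and hence uniformly bounded diameter. With Step 2, this says that $f(xT_\tau)$ uniformly follows $\partial V$.

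Now (3) gives
$$\xi-k=|\tau|\le|\partial V|=\xi'-\sum\xi(V_i)\le\xi'-\sum\rho(V_i)\le\xi'-k\le\xi-k.$$
Equality holds throughout. So $\xi'=\xi$ and $\tau$ is tame. Also $\xi(V_i)=\rho(V_i)$ for each $i$, which forces $\xi(V_i)=1$ and $m=k$. Thus $\varphi(x\tau)=\partial V$ is a splitting. ∎

## 6. All curves are tame

We continue to assume that an admissible map exists, so $\xi'=\xi$.

**Lemma 6.1.** *If $\xi$ is even, every curve $\alpha$ on $S$ belongs to a splitting. If $\xi$ is odd, $\alpha$ belongs to a splitting or is essential in a piece of one.*

*Proof.* By (F2), any multicurve having $k$ complementary domains of complexity one is a splitting.

The components of $S\setminus\alpha$ have total complexity $\xi-1$. If $\xi$ is even, or if there are two components of odd complexity, then they contain $k$ disjoint domains of complexity one. The boundaries of these domains, together with $\alpha$, form a splitting.

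Now let $\xi$ be odd. If $\alpha$ is nonseparating, it lies in a one-holed torus. The complement has complexity $\xi-2$ and supplies $k-1$ further pieces.

In the remaining case $\alpha$ separates $S$ into two sides of even complexity. On each side the total number of handles and punctures of $S$ is even and positive. On each side choose a pair of pants adjacent to $\alpha$ that separates one handle or puncture from the others. Their union is a four-holed sphere containing $\alpha$. Each of its holes either is a puncture or cuts off a surface of odd complexity $\xi_i$. Since $\xi=1+\sum(\xi_i+1)$, we obtain $1+\sum(\xi_i+1)/2=k$ pieces. ∎

**Proposition 6.2.** *Every curve on $S$ is tame.*

*Proof.* Curves belonging to splittings are tame by Proposition 5.1 and Lemma 4.3. So we may assume $\xi=2k-1$ with $k\ge2$. Let $\tau$ be a splitting, and let $\eta$ consist of one curve from each piece. By Lemmas 6.1 and 4.3, it suffices to show that $\eta$ is tame.

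In this parity a splitting has $k-1$ curves. So its complement consists of exactly the $k$ pieces, and all its curves separate. We need the following observation.

> If $\sigma\cup\{a\}$ and $\sigma\cup\{b\}$ are distinct splittings, then $a$ crosses $b$.

Indeed, both curves lie in the unique complexity-three component of the complement of $\sigma$, and each cuts it into two surfaces of complexity one. If they were disjoint, one side of $b$ would be properly contained in one side of $a$, and so would have complexity zero.

For each $\beta\in\tau$ choose $\beta'$ crossing $\beta$ and disjoint from the other curves of the pants decomposition $\tau\cup\eta$. Fix $f$ and $x$. Lemma 4.2 gives $h_\beta\in\langle t_\beta,t_{\beta'}\rangle$, of uniformly bounded length, with $\varphi(xh_\beta\tau)\ne\varphi(x\tau)$.

These two splittings both contain $\varphi(x(\tau\setminus\{\beta\}))$. By the observation, $b_\beta:=\varphi(xh_\beta\beta)$ crosses $\varphi(x\beta)$.

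Put $\Lambda=f(xT_\eta)$. Each $t\in T_\eta$ fixes the curves of $\tau$ and commutes with $h_\beta$. So $\varphi(x\tau)=\varphi(xt\tau)$ is uniformly short at $f(xt)$. Likewise $b_\beta=\varphi(xth_\beta\beta)$ is uniformly short at $f(xth_\beta)$, and therefore at $f(xt)$. Thus all these curves are uniformly short along $\Lambda$.

Each piece $W$ of $\varphi(x\tau)$ has some $\varphi(x\beta)$ in its boundary, so $\pi_W(b_\beta)\ne\emptyset$. Choose $a_W\in\pi_W(b_\beta)$. For $y\in\Lambda$, the curve $y^{-1}a_W\in\pi_{y^{-1}W}(y^{-1}b_\beta)$ lies in a fixed finite set. Hence the pants decomposition $\varphi(x\tau)\cup\{a_W\}_W$ is uniformly short along $\Lambda$. By Lemma 4.1(e), $\Lambda$ uniformly follows it.

Apply Lemma 4.1(d) with each $b_\beta$ in turn. This removes every curve of $\varphi(x\tau)$. So $\Lambda$ uniformly follows a multicurve with at most $k=|\eta|$ components, and $\eta$ is tame. ∎

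## 7. Proof of Theorem A

By Proposition 6.2 and Lemma 4.4, an admissible map $f$ induces an edge-preserving map $\varphi:\mathcal C(S)\to\mathcal C(S')$. Most cases of the next lemma are due to Hernández Hernández and Irmak; see [He]. We deduce all cases from (F7).

**Lemma 7.1.** *If $\xi(S)=\xi(S')\ge2$, every edge-preserving map $\varphi:\mathcal C(S)\to\mathcal C(S')$ is an isomorphism.*

*Proof.* The map extends to a dimension-preserving simplicial map of curve complexes. The link of a multicurve $\sigma$ is the join of the disjointness complexes of its complementary domains. Their total complexity is $j=\xi-|\sigma|$. We show that $\operatorname{lk}\sigma\to\operatorname{lk}\varphi(\sigma)$ is an isomorphism whenever $j\ge1$. The case $\sigma=\emptyset$ is the lemma.

For $j=2$ there are two kinds of link. One is $\mathcal C(S_{0,5})\cong\mathcal C(S_{1,2})$, which has a 5-cycle and no 4-cycle. The other is a join of two infinite discrete sets. A link of the first kind cannot map to a bipartite graph, so it maps isomorphically by (F7).

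If $j=1$, let $\beta\in\sigma$ be a boundary curve of the complementary domain. Then $\operatorname{lk}(\sigma\setminus\{\beta\})$ is of the first kind, and $\operatorname{lk}\sigma$ is the link of $\beta$ in it. So $\operatorname{lk}\sigma$ maps bijectively.

Suppose $j=2$ and $\operatorname{lk}\sigma=X*Y$. By the case $j=1$, each of $X,Y$ maps bijectively onto the link of a vertex in $\operatorname{lk}\varphi(\sigma)$. So $\operatorname{lk}\varphi(\sigma)$ contains a 4-cycle. It is therefore a join, and its factors are $\varphi(X)$ and $\varphi(Y)$.

If $j\ge3$, both links are connected and simply connected. Indeed, each is either a curve complex of complexity at least 3, or the join of a connected complex with a nonempty complex. By induction on $j$, the map is an isomorphism on every vertex link. It is therefore a covering, and hence an isomorphism. ∎

Part 1 of Theorem A now follows from Proposition 5.1, Lemma 7.1 and (F7).

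For part 2, (F7) gives $g\in G$ inducing $\varphi$. Fix a finite filling set of curves $\Delta$, so that $\mathrm{Fix}(\Delta)$ is finite. By tameness, $gx\Delta=\varphi(x\Delta)$ is uniformly short at $f(x)$. It is also uniformly short at $gx$. Lemma 4.1(a) gives a uniform $M'$ with
$$f(x)\in\mathrm{Fix}(gx\Delta)\,gx\,B(M')=gx\,\mathrm{Fix}(\Delta)\,B(M').$$
So $d(f(x),gx)$ is uniformly bounded. ∎

## 8. Proof of Theorem B

To prove the first assertion we may replace $S_{1,2}$ by $S_{0,5}$, so assume $S\ne S_{1,2}$. Choose $L$ so that both maps are $L$-regular. Call the first map $p:G\to\Gamma$, and normalise it so that $p(1)=1$. Let $\mathcal Q$ be the nonempty set of all $L$-regular maps $\Gamma\to G$. It is closed under pointwise limits and under left translations of the source and target.

For $q\in\mathcal Q$ and $\gamma\in\Gamma$, the map $x\mapsto q(\gamma p(x))$ is $L^2$-regular. By Theorem A it is within a uniform distance $M$ of some map $x\mapsto gx$. In particular $d(g,q(\gamma))\le M$. Given $y\in G$, the point $\gamma'=\gamma p(g^{-1}y)$ therefore satisfies
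$$d(q(\gamma'),y)\le M,\qquad d(\gamma,\gamma')\le L\big(d(q(\gamma),y)+M\big).\tag{6}$$

Call $q^{-1}(yB(M))$ a *thick fibre*. It has at most $L|B(M)|$ points. Let $m\ge1$ be the largest integer such that, for every $n$, some thick fibre of some member of $\mathcal Q$ contains $m$ points pairwise at least $n$ apart.

After translating, we obtain maps $q_n\in\mathcal Q$ and points $\gamma_n^1=1,\gamma_n^2,\dots,\gamma_n^m$ in $q_n^{-1}(B(M))$ that are pairwise at least $n$ apart. A subsequence of the $q_n$ converges pointwise to some $q_\infty\in\mathcal Q$.

We claim that the thick fibres of $q_\infty$ have diameter at most some constant $C$. Otherwise, for each $j$, some $q_\infty^{-1}(yB(M))$ contains two points at least $j$ apart. For large $n$ they also lie in $q_n^{-1}(yB(M))$. By (6), this set contains a point within $L(|y|+2M)$ of each of $\gamma_n^2,\dots,\gamma_n^m$. For large $n$, these $m+1$ points are pairwise at least $j$ apart. This contradicts the maximality of $m$.

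Apply (6) to $q_\infty$ with $y=q_\infty(\gamma'')$. Then $\gamma'$ and $\gamma''$ lie in one thick fibre, so
$$d(\gamma,\gamma'')\le L\big(d(q_\infty(\gamma),q_\infty(\gamma''))+M\big)+C.$$
Also $q_\infty$ is coarsely surjective by (6). Hence it is a quasi-isometry.

Composing the two given maps with $q_\infty$ and its coarse inverse gives regular self-maps of $G$. These are quasi-isometries by Theorem A, so the given maps are too. The final assertion is then [BKMM, Theorem 1.2], in the form stated in the last section of that paper. ∎
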